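\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{Longest cycles in $k$-connected graphs: a proof of Jung's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dirac proved that a non-hamiltonian 2-connected graph with minimum degree $\delta$ has a cycle of length at least $2\delta$. Jung conjectured in 1990 that if $C$ is a longest cycle of a $k$-connected graph $G$ with minimum degree $\delta$, and $G-V(C)$ contains a path on $k-1$ vertices, then $C$ has length at least $k(\delta-k+2)$. We prove this conjecture for all $k$ and $\delta$ using Kopylov's disintegration method. We then deduce the minimum degree form of a conjecture of Bondy from 1980 for graphs of every order; Ma, Ning, and Zhao recently proved it for sufficiently large graphs. We also obtain the corresponding bound for longest paths.
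\end{abstract}

\section{Introduction}

In \cite{Dirac}, Dirac bounded the circumference of a graph from below in terms of its minimum degree. Throughout, $|C|$ denotes the length of a cycle $C$.

\begin{thm}[Dirac \cite{Dirac}]\label{dirac}
Let $C$ be a longest cycle of a 2-connected graph $G$ with minimum degree $\delta$. If $C$ misses a vertex of $G$, then $|C|\geq 2\delta$.
\end{thm}

When the minimum degree is too small to force a hamiltonian cycle, it may still restrict the part of the graph that a longest cycle misses.

\begin{thm}[Nash-Williams \cite{NW}]\label{nw}
Let $C$ be a longest cycle of a 2-connected $n$-vertex graph $G$ with minimum degree at least $(n+2)/3$. Then $G-V(C)$ has no edges.
\end{thm}

Bondy and Jung proposed the following extensions of Theorems \ref{nw} and \ref{dirac} to higher connectivity.

\begin{conj}[Bondy \cite{Bondy}, minimum degree form]\label{bondy}
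Let $k\geq 2$, and let $C$ be a longest cycle of a $k$-connected $n$-vertex graph $G$ with minimum degree at least $\frac{n+k(k-1)}{k+1}$. Then $G-V(C)$ has no path on $k$ vertices.
\end{conj}

\begin{conj}[Jung \cite{Jung}]\label{jung}
Let $k\geq 2$, and let $C$ be a longest cycle of a $k$-connected graph $G$ with minimum degree $\delta$. If $G-V(C)$ has a path on $k-1$ vertices, then $|C|\geq k(\delta-k+2)$.
\end{conj}

The extremal examples for both conjectures belong to one family. For $m>a\geq 2$ and $b\geq 1$, join every vertex of $K_a$ to every vertex of $m$ disjoint copies of $K_b$. This graph is $a$-connected, has minimum degree $a+b-1$ and circumference $a(b+1)$, and each longest cycle misses a copy of $K_b$. When $\delta\geq 2k-2$, both $(a,b)=(k,\delta-k+1)$ and $(a,b)=(\delta-k+2,k-1)$ attain the bound in Conjecture \ref{jung}. When $a=k$, $b\geq k$, and $m=k+1$, the minimum degree is $\frac{n+k(k-1)-1}{k+1}$, so the hypothesis of Conjecture \ref{bondy} cannot be weakened.

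Jung's conjecture was verified for small values of $k$; see Jung \cite{Jung} and Fan \cite{Fan}. For general $k$, the strongest results known to us are those of Ma, Ning, and Zhao \cite{MNZ}. Using a depth-first search lemma and an average degree version of a theorem of Bondy and Jackson \cite{BJ}, they gave a partial solution of Conjecture \ref{jung} and proved Conjecture \ref{bondy} for sufficiently large graphs. Without a restriction on the order, Conjecture \ref{bondy} was known only for $k\leq 3$ (see \cite{MNZ}). A bound of Jung's type also appears in their work on intersections of longest cycles \cite{MNZ2}.

Here we prove both conjectures as stated above. For Jung's conjecture, we only need the degree condition on one component outside the cycle.

\begin{thm}\label{main}
Let $\delta\geq k\geq 2$ be integers. Let $C$ be a longest cycle of a $k$-connected graph $G$, and let $H$ be a component of $G-V(C)$ whose vertices all have degree at least $\delta$ in $G$. If $H$ has a path on $k-1$ vertices, then
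\[|C|\geq k(\delta-k+2).\]
\end{thm}

\begin{cor}\label{corbondy}
Conjecture \ref{bondy} holds for all $k$ and $n$.
\end{cor}

Bondy's original formulation assumes only that any $k+1$ independent vertices have degree sum at least $n+k(k-1)$. We do not prove that stronger statement.

Theorem \ref{main} also has a version for paths.

\begin{cor}\label{corpath}
Let $k\geq 1$, and let $P$ be a longest path of a $k$-connected graph $G$ with minimum degree $\delta$. If $G-V(P)$ has a path on $k$ vertices, then $P$ has at least $(k+1)(\delta-k+2)-1$ vertices.
\end{cor}

We derive these results from a statement about the component $H$ alone. It requires two definitions.

\medskip
{\bf Definition}. A graph with at least two vertices is {\em $q$-long} if any two distinct vertices are the ends of a path with at least $q$ edges.

\medskip
{\bf Definition}. A {\em comb} in a graph $H$ consists of a path $P$, called the {\em spine}, and some pairwise disjoint paths, each of which meets $P$ exactly in its first vertex. These paths may be single vertices. Their last vertices are the {\em teeth}. If $S$ is the set of teeth, then the {\em weight} of the comb is
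\[\min_{w\in S}d_H(w)+\sum_{w\in S}d_H(w).\]

\begin{thm}\label{comb}
Let $q\geq 0$ be an integer, and let $H$ be a connected graph with a path on $q+1$ vertices. Then $H$ contains a $q$-long subgraph with at least $q+2$ vertices, or a comb with $q+1$ teeth and weight at most $q(q+2)$.
\end{thm}

Either outcome forces $C$ to be long. In the first case we use the connectivity of $G$, and in the second we use the many edges from the teeth to $C$.

The proof of Theorem \ref{comb} adapts the disintegration method of Kopylov \cite{Kopylov}, in the form used by Luo \cite{Luo} to count cliques in graphs of small circumference. In that method, one repeatedly deletes vertices whose degree is at most about half the target length. If nothing remains, the desired count follows from the bound on the deleted degrees. Otherwise a closure argument turns the remaining core into a clique, and the size of this clique gives a better bound on the degrees outside it. We apply this scheme to the weight of a comb in place of the number of cliques. Menger's theorem provides the link: if a tooth of an optimal comb has large degree, then some subgraph has large minimum degree.

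Section 2 contains the proof of Theorem \ref{comb}. The other results are deduced in Section 3.

\section{Proof of Theorem \ref{comb}}

We use the following two known results.

\begin{lem}[Li and Ning \cite{LN}]\label{lining}
Let $x,y$ be distinct vertices of a 2-connected $n$-vertex graph. If at least $(n-1)/2$ of the vertices other than $x$ and $y$ have degree at least $d$, then there is an $x,y$-path with at least $d$ edges.
\end{lem}

\begin{lem}[Bondy and Chv\'atal \cite{BC}]\label{closure}
Let $x,y$ be nonadjacent vertices of an $n$-vertex graph $F$ with $d_F(x)+d_F(y)\geq n+1$. If $F+xy$ is hamiltonian-connected, then so is $F$.
\end{lem}

A hamiltonian-connected graph on $q+1\geq 2$ vertices is $q$-long. We also need a fact due to Bondy and Jackson \cite{BJ}:
\begin{equation}\label{bj}
\mbox{\em a 2-connected graph with at most one vertex of degree less than $d$ is $d$-long.}
\end{equation}
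It is immediate for graphs on three or four vertices, and follows from Lemma \ref{lining} otherwise.

Our first lemma finds a vertex of small degree in any set with few outside neighbors.

\begin{lem}\label{low}
Let $q\geq 2$, and let $H$ be a graph with no $q$-long subgraph. If $R\subseteq V(H)$ is nonempty and has at most $s$ neighbors outside $R$, then some $v\in R$ satisfies
\[d_H(v)\leq \max\{q-1,\ s+\lfloor q/2\rfloor\}.\]
\end{lem}

\begin{proof}
Suppose not. Call a vertex of a graph {\em high} if its degree in that graph is at least $q$, and {\em low} otherwise. Call a graph {\em admissible} if it has a high vertex and at most $(q-1)/2$ low vertices.

Consider the subgraph induced by $R$ and $\lfloor (q-1)/2\rfloor$ of its outside neighbors, or all of them if there are fewer. In this subgraph each vertex of $R$ either keeps its degree from $H$, or has degree at least
\[s+\lfloor q/2\rfloor+1-\bigl(s-\lfloor (q-1)/2\rfloor\bigr)=q.\]
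So $H$ has an admissible subgraph. Choose one, $F$, whose order $n$ is smallest. Then $F$ is connected, $n\geq q+1$, and $F$ has at least $(q+3)/2$ high vertices. If $q=2$, then $F$ has no low vertices and so contains a cycle, which is 2-long. Thus $q\geq 3$.

Suppose $F$ has a cut vertex $c$. Write $F=F_1\cup F_2$, where $F_1$ and $F_2$ share only $c$ and each has at least two vertices. If $F_i-c$ contains no low vertex of $F$, then $F_i$ is admissible. If both $F_1-c$ and $F_2-c$ contain low vertices of $F$, choose $i$ so that $F_i-c$ contains a high vertex of $F$. Then $F_i$ has no more low vertices than $F$, and again it is admissible. Both cases contradict the choice of $F$, so $F$ is 2-connected.

If $n=q+1$, then each high vertex is adjacent to all other vertices. Any two nonadjacent vertices then have degree sum at least $q+3$, and $F$ is hamiltonian-connected by Lemma \ref{closure}. If $n\geq q+2$, then outside any two given vertices there are at least $n-2-(q-1)/2\geq (n-1)/2$ high vertices, and Lemma \ref{lining} applies. In both cases $F$ is $q$-long, a contradiction.
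\end{proof}

Next we choose the teeth of a comb greedily.

\begin{lem}\label{greedy}
Let $P$ be a path on at least $q+1$ vertices in a graph $H$. Then there is a comb with spine $P$ and teeth $w_0,\ldots,w_q$ with the following property. For each $0\leq i\leq q$ there is a set $Z_i$ of at most $i$ vertices such that every vertex in a component of $H-Z_i$ meeting $P$ has degree at least $d_H(w_i)$ in $H$.
\end{lem}

\begin{proof}
The sets of vertices that can be joined to $V(P)$ by pairwise disjoint, possibly trivial, paths are the independent sets of a matroid on $V(H)$ (Perfect \cite{Perfect}). Its rank is $|V(P)|\geq q+1$. For $i=0,\ldots,q$, choose a new vertex $w_i$ of smallest degree such that $\{w_0,\ldots,w_i\}$ is independent. Take disjoint paths from $w_0,\ldots,w_q$ to $V(P)$, and stop each one when it first meets $P$. This gives the comb.

The set $A_i$ of vertices with degree less than $d_H(w_i)$ lies in the span of $\{w_0,\ldots,w_{i-1}\}$. So there are at most $i$ disjoint paths from $A_i$ to $V(P)$. By Menger's theorem, some set $Z_i$ of at most $i$ vertices meets all paths from $A_i$ to $V(P)$.
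\end{proof}

The last lemma will handle a large core that cannot be split by two vertices. Its case $K=H$ follows from a theorem of Enomoto \cite{Enomoto}.

\begin{lem}\label{bigcore}
Let $q\geq 5$, and let $K$ be a subgraph of a graph $H$ such that $K$ has at least $q+1$ vertices and minimum degree at least $d=\lceil q/2\rceil+1$. Suppose that for every set $W$ of at most two vertices, $V(K)\setminus W$ lies in one component of $H-W$. Then $H$ has a $q$-long subgraph.
\end{lem}

\begin{proof}
Consider all graphs $T\supseteq K$ such that $H$ contains a subdivision of $T$ and the hypothesis on the sets $W$ holds in $T$. Choose one with the fewest vertices.

We claim that $T$ is 3-connected. Otherwise let $W$ be a smallest separating set, so that $|W|\leq 2$. Some component $F$ of $T-W$ avoids $K$. Delete $F$, and if $|W|=2$, make the two vertices of $W$ adjacent. In that case they are joined in $T$ by a path through $F$, by the minimality of $W$. So $T$ contains a subdivision of the new graph $T'$. Also, any path in $T$ with both ends in $T'$ yields a path in $T'$ with the same ends on a subset of its vertices. Hence the hypothesis holds in $T'$, contrary to the choice of $T$.

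Subdividing an edge $xy$ of a $q$-long graph by a new vertex $z$ gives a $q$-long graph. Only the pairs $z,v$ need checking, and by symmetry we may assume $v\neq x$. Take an $x,v$-path with at least $q$ edges in the old graph. If it begins with $xy$, replace $x$ by $z$; otherwise add $z$ before $x$. It is therefore enough to show that $T$ is $q$-long.

Let $Q$ be a longest path in $T$ between two given vertices. It has at least three vertices. Suppose it has fewer than $q$ edges. Then $K-V(Q)$ is nonempty. Let $B$ be a block of $K-V(Q)$ containing at most one cut vertex of $K-V(Q)$; here $B$ may be a vertex or an edge. Among the vertices of $B$ that are not cut vertices, let $w$ have the most neighbors on $Q$, say $a$ of them. Each of these vertices then has degree at least $d-a$ in $B$.

No two neighbors of $w$ are consecutive on $Q$, so $2(a-1)<q\leq 2d-2$. Thus $a\leq d-1$, and $B$ has at least two vertices. Moreover $B$ is $(d-a)$-long: either \eqref{bj} applies, or $B$ is an edge and $a=d-1$.

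We will choose a set $Y\subseteq V(Q)$ containing all neighbors of $w$ on $Q$, and for each $y\in Y$ a path from some vertex $b(y)$ of $B$ to $y$. These paths will have no internal vertices in $B\cup Q$ and will be disjoint outside $B$. Unless stated otherwise, the path to $y$ is the edge $wy$. List $Y$ in order along $Q$. Since $Q$ is longest, consecutive members $y,y'$ are at distance at least 2 on $Q$, and at distance at least $2+d-a$ if $b(y)\neq b(y')$. So if $|Y|\geq d$, or if $b(y)$ changes at least twice along the list, then $Q$ has at least
\[2(a-1)+2(d-a)=2d-2\geq q\]
edges, a contradiction.

If $B$ has at least three vertices, use three disjoint paths from $B$ to $Q$. Then $b(y)$ takes at least three values, so it changes at least twice.

If $B$ is an edge $ww'$, then $a=d-1\geq 3$. The 2-connected graph $T-w$ has two paths from $w'$ to $Q$ that share only $w'$. If one of them ends at a non-neighbor of $w$, use it to get $|Y|=d$. If one of them ends at a neighbor of $w$ other than the first or last on $Q$, use it to get two changes. Otherwise they end at the first and last neighbors of $w$, and using both gives two changes.
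\end{proof}

{\bf Definition}. The {\em $t$-disintegration} of a graph repeatedly deletes a vertex whose current degree is at most $t$, for as long as there is one. What remains is the {\em $(t+1)$-core}. It may be empty, and it contains every subgraph with minimum degree at least $t+1$.

\medskip
{\em Proof of Theorem \ref{comb}}. If $H$ has exactly $q+1$ vertices, take a hamiltonian path with all its vertices as teeth. If $H$ has more vertices and $q\leq 1$, then $H$ itself is $q$-long. So let $q\geq 2$, and suppose that $H$ is a counterexample. We first show that
\[\mbox{\em $H$ has no $q$-long subgraph.}\]

A $q$-long subgraph $B$ would have exactly $q+1$ vertices, so it would be hamiltonian-connected and hence 2-connected. Any 2-connected graph containing $B$ is $q$-long, because any two of its vertices can be joined to $B$ by disjoint paths. Thus we may take $B$ to be a block of $H$.

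A vertex of $B$ that is not a cut vertex of $H$ has degree at most $q$. For a cut vertex $b$ of $H$ in $B$, the component of $H-E(B)$ containing $b$ contains an end-block of $H$. Some non-cut vertex of this end-block has degree at most $q$, since otherwise the end-block has at least $q+2$ vertices and is $q$-long by \eqref{bj}. Different vertices of $B$ lie in different components of $H-E(B)$. So a hamiltonian path of $B$ is the spine of a comb with $q+1$ teeth, each of degree at most $q$. This is a contradiction.

\medskip
Now apply Lemma \ref{greedy} to any path $P$ on at least $q+1$ vertices. Write $d_i=d_H(w_i)$, and let $R_i$ be the set of vertices in the components of $H-Z_i$ that meet $P$. Then $R_i$ is nonempty, its outside neighbors lie in $Z_i$, and its vertices have degree at least $d_i$. By Lemma \ref{low},
\begin{equation}\label{basic}
d_i\leq \max\{q-1,\ i+\lfloor q/2\rfloor\}\qquad\mbox{for } 0\leq i\leq q.
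\end{equation}
Since $H$ is a counterexample, we also have
\begin{equation}\label{heavy}
d_0+\sum_{i=0}^q d_i>q(q+2).
\end{equation}
For $q=2,3,4$, inequality \eqref{basic} bounds the left side of \eqref{heavy} by $7,13,24$, while the right side is $8,15,24$. Hence $q\geq 5$.

Set $t=\lceil q/2\rceil$, apply $t$-disintegration to $H$, and let $K$ be the resulting core. We claim that
\[\mbox{\em $K$ has at most $q$ vertices.}\]

Suppose not. By Lemma \ref{bigcore}, there is a partition $V(H)=V_1\cup W\cup V_2$ such that $|W|\leq 2$, there are no edges between $V_1$ and $V_2$, and $K$ meets both $V_1$ and $V_2$. The subgraph $K_j$ of $K$ induced by $V(K)\cap V_j$ has minimum degree at least $t-1$. So every vertex of $K_j$ starts a path on $t$ vertices in $K_j$. Extend a shortest path from $K_1$ to $K_2$ by such a path at each end. The result is a path $P$ on at least $2t+1\geq q+1$ vertices, with at least $t$ vertices in each $V_j$. For this path we show that
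\begin{equation}\label{split}
d_i\leq \max\{q-1,\ \lfloor i/2\rfloor+2+\lfloor q/2\rfloor\}\qquad\mbox{for } 0\leq i\leq q.
\end{equation}

The outside neighbors of $R_i\cap V_j$ lie in $(Z_i\cap V_j)\cup W$. So \eqref{split} follows from Lemma \ref{low} whenever some $j$ satisfies both $|Z_i\cap V_j|\leq\lfloor i/2\rfloor$ and $R_i\cap V_j\neq\emptyset$. The first condition holds for at least one $j$. If the second fails for $j$, then $V(P)\cap V_j\subseteq Z_i$, so $|Z_i\cap V_j|\geq t$. The only remaining case is therefore $i=q=2t$, with $|Z_i\cap V_1|=|Z_i\cap V_2|=t$ and $R_i\subseteq W$. Here a vertex of $R_i$ has degree at most $|Z_i|+1=q+1$, and \eqref{split} again holds.

By \eqref{split}, we have $d_q\leq q+2$, both $d_{q-1}$ and $d_{q-2}$ are at most $q+1$, and all other $d_i$ are at most $q$. By \eqref{basic}, each of $d_0,d_1,d_2$ is at most $q-1$. Since $d_0$ is counted twice, the left side of \eqref{heavy} is at most $q(q+2)+4-4$. This contradiction proves the claim.

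\medskip
From now on, let $P$ be a path on exactly $q+1$ vertices, and let $w_i$, $d_i$, $Z_i$, and $R_i$ refer to this path. Suppose first that $d_i\leq t+i$ for every $i$. If $q$ is even, then the left side of \eqref{heavy} is at most $(q+2)q/2+\binom{q+1}{2}\leq q(q+2)$. If $q$ is odd, then \eqref{basic} also gives $d_q\leq t+q-1$, and the left side is at most
\[\frac{(q+2)(q+1)}{2}+\binom{q+1}{2}-1=q(q+2).\]
Both are impossible. So there is a least index $s$ with $d_s\geq t+s+1$. By \eqref{basic} we have $d_s\leq q-1$, and hence
\begin{equation}\label{ts}
t\leq q-s-2.
\end{equation}

Write $R=R_s$ and $Z=Z_s$. The graph $H[R]$ has minimum degree at least $d_s-s\geq t+1$. Thus it lies in $K$, and $|R|\leq q$. The teeth $w_0,\ldots,w_{s-1}$ have degree less than $d_s$, so each of the $s$ paths of the comb leading to them meets $Z$. It follows that $Z$ consists of one vertex from each of these paths. Let $U$ be the set of vertices of $P$ on none of these paths. Then $U\subseteq R$ and $|U|=q+1-s$. Setting $m=q+1-|R|$, we get $1\leq m\leq s$. Next we show that
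\[\mbox{\em fewer than $m$ vertices of $Z$ have at least $m+2$ neighbors in $R$.}\]

Otherwise, $R$ and $m$ such vertices induce a graph $F$ on $q+1$ vertices. We successively join nonadjacent pairs in $F$ with degree sum at least $q+2$. Since $2(t+1)\geq q+2$, we can first make $R$ a clique. Since $(|R|-1)+(m+2)=q+2$, we can then join each of the $m$ vertices to all of $R$. Finally $|R|\geq t+2$, so we can join these $m$ vertices to each other. By Lemma \ref{closure}, $F$ is hamiltonian-connected, and so it is $q$-long. This is a contradiction.

Each vertex of $U$ has at most $|R|-1=q-m$ neighbors in $R$, and its other neighbors are in $Z$. Therefore
\begin{eqnarray*}
\sum_{u\in U}d_H(u)&\leq&(q-m)|U|+(m-1)|U|+(s-m+1)(m+1)\\
&\leq& q(q+1-s)+\frac{(s+2)^2}{4}.
\end{eqnarray*}
Consider the comb with spine $P$ whose $q+1$ teeth are $w_0,\ldots,w_{s-1}$ and the vertices of $U$. Recall that $s\geq 1$ and that $d_i\leq t+i$ for $i<s$. By \eqref{ts}, the weight of this comb is at most
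\begin{eqnarray*}
d_0+\sum_{i<s}d_i+\sum_{u\in U}d_H(u)
&\leq&(s+1)(q-s-2)+\binom{s}{2}+q(q+1-s)+\frac{(s+2)^2}{4}\\
&=&q(q+2)-\frac{s^2+10s+4}{4}.
\end{eqnarray*}
So $H$ is not a counterexample. \qed

\section{Proof of Theorem \ref{main}, Corollary \ref{corbondy}, and Corollary \ref{corpath}}

We begin by turning a comb of small weight into a bound on $|C|$. This uses the standard comparison of arcs of a longest cycle with paths outside it, as in \cite{Fan}. Part (b) below is, in its minimum degree form, an inequality of Nikoghosyan \cite{Nik}.

\begin{lem}\label{arcs}
Let $C$ be a longest cycle of a graph $G$, and let $H$ be a component of $G-V(C)$ whose vertices all have degree at least $\delta$ in $G$.
\begin{itemize}
\item[(a)] If $0\leq q\leq\delta-2$ and $H$ has a comb with $q+1$ teeth and weight at most $q(q+2)$, then $|C|\geq (q+2)(\delta-q)$.
\item[(b)] If a longest path of $H$ has $p\leq \delta-1$ vertices, then $|C|\geq (p+1)(\delta-p+1)$.
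\end{itemize}
\end{lem}

\begin{proof}
(a) Number the teeth $u_0,\ldots,u_q$ in the order in which their paths leave the spine. Then $H$ has a $u_i,u_j$-path with at least $|i-j|$ edges for all $i$ and $j$. Let $d=\min_i d_H(u_i)$, so that $d\leq q$. Let $X$ be the set of vertices of $C$ adjacent to a tooth. Then $|X|\geq\delta-d\geq 2$. For $x\in X$, let $\alpha(x)$ and $\beta(x)$ be the least and the greatest index of a tooth adjacent to $x$.

Orient $C$, and let $y$ be the next member of $X$ after $x$. There is an $x,y$-path through $H$ with at least $\beta(x)-\alpha(y)+2$ edges. Since $C$ is longest, the arc from $x$ to $y$ is at least this long. Also, $x$ is adjacent to at most $\beta(x)-\alpha(x)+1$ teeth. Summing over the arcs gives
\begin{eqnarray*}
|C|&\geq&\sum_{x\in X}\bigl(\beta(x)-\alpha(x)+2\bigr)\ \geq\ |X|+\sum_{i=0}^q\bigl(\delta-d_H(u_i)\bigr)\\
&\geq&(q+2)\delta-d-\sum_{i=0}^q d_H(u_i)\ \geq\ (q+2)(\delta-q).
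\end{eqnarray*}

(b) Any $q$-long graph with at least $q+2$ vertices has a path on $q+2$ vertices. For $q\leq 1$ this holds because the graph is connected. For $q\geq 2$, each edge lies on a cycle of length at least $q+1$, and a cycle of length exactly $q+1$ has an outside neighbor. So Theorem \ref{comb} with $q=p-1$ must give a comb, and (a) applies.
\end{proof}

{\em Proof of Theorem \ref{main}}. Let $f(x)=x(\delta+2-x)$. This function is concave, and $f(k)=f(\delta-k+2)$. If $\delta-k+2<k$, replace $k$ by $\delta-k+2\geq 2$. The hypotheses still hold and the conclusion is unchanged. So we may assume $k\leq\delta-k+2$.

Let $p\geq k-1$ be the number of vertices of a longest path in $H$. If $p\leq\delta-k$, then $k\leq p+1\leq\delta-k+2$, and Lemma \ref{arcs}(b) gives $|C|\geq f(p+1)\geq f(k)$.

Otherwise, apply Theorem \ref{comb} with $q=\delta-k$. If it gives a comb, then $|C|\geq k(\delta-k+2)$ by Lemma \ref{arcs}(a). So suppose it gives a $q$-long subgraph $B$ with at least $q+2\geq k$ vertices. Since $G$ has minimum degree at least $k$, the cycle $C$ has more than $k$ vertices. By Menger's theorem, there are $k$ disjoint paths from $B$ to $C$ with no internal vertices in $B\cup C$. Their ends divide $C$ into $k$ arcs. The two ends of each arc are joined by a path through $B$ with at least $q+2$ edges and no internal vertex on $C$. As $C$ is longest, each arc has at least $q+2$ edges. Hence $|C|\geq k(q+2)=k(\delta-k+2)$. \qed

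\bigskip
{\em Proof of Corollary \ref{corbondy}}. Let $\delta\geq k$ be the minimum degree of $G$. The degree hypothesis is equivalent to
\begin{equation}\label{order}
n\leq (k+1)(\delta-k+2)-2.
\end{equation}
Suppose a component $H$ of $G-V(C)$ has a longest path on $p\geq k$ vertices. If $p\geq\delta-k+1$, then Theorem \ref{main} gives
\[n\geq |C|+p\geq k(\delta-k+2)+\delta-k+1=(k+1)(\delta-k+2)-1.\]
If $p\leq\delta-k$, then Lemma \ref{arcs}(b) gives
\[n\geq |C|+p\geq (p+1)(\delta-p+2)-1\geq (k+1)(\delta-k+2)-1,\]
since $(p+1)(\delta-p+2)$ is concave in $p$ and takes the same value at $p=k$ and $p=\delta-k+1$. Both cases contradict \eqref{order}. \qed

\bigskip
{\em Proof of Corollary \ref{corpath}}. Form $G'$ from $G$ by adding a vertex $z$ joined to every vertex. Then $G'$ is $(k+1)$-connected, and each vertex of $G$ has degree at least $\delta+1$ in $G'$. A cycle of length $\ell$ in $G'$ contains a path of $G$ on $\ell-1$ vertices, so $P$ and $z$ form a longest cycle of $G'$. Theorem \ref{main}, with $k+1$ and $\delta+1$ in place of $k$ and $\delta$, gives $|V(P)|+1\geq (k+1)(\delta-k+2)$. \qed

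\end{document}
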